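\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]

\newcommand{\g}{\mathfrak g}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{Rotation-invariant web bases for all simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every simple Lie algebra $\g$ and generic $q$ we construct bases of
planar diagrams for the invariant tensors of $U_q(\g)$ which are preserved
by rotation. The diagrams are indexed by closed lattice walks, and rotation
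corresponds to promotion. Their edges are labelled by fundamental
representations. They can be taken to be trivalent except for at most one
vertex, which has bounded valence and lies at a centre of symmetry. In
general this vertex cannot be avoided.
\end{abstract}
\maketitle

\section{Introduction}
This paper constructs bases of invariant tensors in which each element is
a single planar diagram, or web, and in which a rotated basis diagram is
again a basis diagram. The tensors lie in tensor products of fundamental
representations of $U_q(\g)$, where $\g$ is any simple Lie algebra and
the ground field is $\Q(q)$. Each requirement is familiar on its own.
The dual canonical basis is preserved by rotation up to sign
\cite[Chapter 28]{Lu}, as is the Satake basis \cite{FK}, but their
elements are not given as diagrams. The bases of \cite{WeA,Fo,El} in
type $A$ consist of diagrams but depend on a base point.

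The problem goes back to Kuperberg \cite{Ku}, whose bases in rank two
have both properties. Gaetz, Pechenik, Pfannerer, Striker and Swanson
found such bases for $\mathfrak{sl}_4$ \cite{G1} and for invariants of
$\mathfrak{sl}_r$ of Pl\"ucker degree two \cite{G2}. In the other types of
rank at least three, the results we know concern particular
representations: the spin representation of $\mathfrak{so}_7$
\cite{WeB}, and the vector representation of $\mathfrak{sp}_{2r}$, treated
at $q=1$ in \cite{RW} and in part for generic $q$ in \cite{BERT}.
Bodish, Elias and Rose \cite{BER} record the construction of non-elliptic
rotation-invariant web bases in higher rank as an open problem.

We obtain rotation-invariant web bases in all types, in two forms.
Theorem \ref{main} uses a finite set of vertices depending only on $\g$.
A diagram with $n$ boundary points has $O(n^2)$ vertices, and its tensor
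reduces at $q=0$ to the lattice walk which indexes it. Rotation of
diagrams corresponds to promotion of walks, as it does for
$\mathfrak{sl}_2$ and $\mathfrak{sl}_3$ \cite{PPR}. Theorem \ref{triv}
replaces these diagrams by ordinary trivalent webs. The only exception
is that a diagram with symmetry of order $d$ may have one $d$-valent
vertex at its centre, for finitely many values of $d$. The tetravalent
vertex in Kuperberg's basis for $B_2$ is of this kind, and
Example \ref{need} shows that such vertices are necessary.

We do not obtain every property of the bases in rank two. Our diagrams
depend on choices, and we have no description of them by forbidden faces.
In particular the trivalent diagrams may contain squares, so the
non-ellipticity asked for in \cite{BER} remains open. We make no
claim about bases over $\mathbb Z[q,q^{-1}]$ or at $q=1$.

The method comes from Westbury's bijection between lattice walks and
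non-positive trivalent graphs \cite{We}, which develops the growth
algorithm of \cite{KK}. He assembles a $G_2$ diagram from triangles and
diamonds whose labels reproduce the tensor product rule for crystals.
The assembly starts from a base point, and an intrinsic description of
the diagrams shows that the resulting set does not depend on it. No such
description is known in general. Instead we take the pieces to be module
maps which reduce at $q=0$ to maps of crystals. All ways of growing a
diagram for a given walk then agree at $q=0$, so we may grow each diagram
in the way that suits its symmetry. Two things have to be proved. A
symmetric walk can be grown symmetrically from a walk of period one
(Proposition \ref{shrink}). All but finitely many walks of period one are
represented by a ring of triangles (Proposition \ref{wheel}).

\section{Lattice walks}
Let $\alpha_i$ be the simple roots of $\g$, let $\omega_i$ be the
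fundamental weights and let $\rho$ be the sum of the $\omega_i$. Put
$c(\nu)=(\nu,\nu+2\rho)$. The simple module $V(\lambda)$ has dual
$V(\lambda^*)$ and crystal $B(\lambda)$, with highest element $u_\lambda$
and lowest element $\ell_\lambda$. We write $V_i=V(\omega_i)$ and
$B_i=B(\omega_i)$. A crystal element $b$ has two dominant weights
$\ve(b)=\sum\ve_i(b)\omega_i$ and $\vp(b)=\sum\vp_i(b)\omega_i$, called
$D$ and $H$ in \cite{We}, and $\wt b=\vp(b)-\ve(b)$. Our convention is
that $f_i$ acts on the second factor of $b\otimes b'$ exactly when
$\vp_i(b)\le\ve_i(b')$. The \emph{Cartan component} of a tensor product
is the one generated by the product of the highest elements.

\begin{defn}
A closed walk of length $n$ and type $(i_1,\dots,i_n)$ is an element
$b_1\otimes\dots\otimes b_n$ of $B_{i_1}\otimes\dots\otimes B_{i_n}$ such
that, for $\lambda_k=\wt b_1+\dots+\wt b_k$, each
$\lambda_{k-1}-\ve(b_k)$ is dominant and $\lambda_n=0$.
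\end{defn}
These are the highest elements of weight zero, so their number is the
dimension of $\Inv(V_{i_1}\otimes\dots\otimes V_{i_n})$.

We recall three standard facts about tensor products of simple modules;
see \cite{Ka} for crystal lattices and \cite[Chapter 2]{NT} for adjoints,
duals and braidings. When roots of scalars are needed we extend $\Q(q)$
to the field of real Puiseux series, ordered so that $q$ is positive and
infinitesimal. This does not affect linear independence. We write
$v\equiv v'$ if $v$ and $v'$ lie in the crystal lattice and agree at
$q=0$, and similarly for maps.

\smallskip
(a) By a \emph{crystal map} we mean a map which sends each component
either isomorphically onto a component or to zero. Every crystal map has
a \emph{lift}: a module map over $\Q(q)$ which preserves the lattices and
reduces to it. The isotypic projections preserve the lattice.

(b) Each module has a positive definite contravariant form, and these
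forms are compatible with tensor products. The lattice consists of the
$v$ for which $(v,v)$ has no pole at $q=0$, and the crystal basis is
orthonormal at $q=0$. The adjoint $f^\dagger$ of a module map is a module
map. Cups and caps can be chosen adjoint to each other, with a closed loop
equal to the quantum dimension $\dim_q$. Taking adjoints then reflects
diagrams, and the rotation
\[ \rot\colon\Inv(V(\lambda)\otimes Y)\to\Inv(Y\otimes V(\lambda)) \]
is an isometry. A full turn is the identity. A cup rescaled to have
length one is called a \emph{unit cup}; it is
$\equiv\pm u_\lambda\otimes\ell_{\lambda^*}$.

(c) There is a braiding $\sigma$, with $\sigma_{X,Y}^\dagger=\sigma_{Y,X}$,
whose twist $\vartheta$ acts on $V(\nu)$ by $q^{-c(\nu)}$. On
$V(\lambda)\otimes V(\mu)$ the map $\hat\sigma=q^{(\lambda,\mu)}\sigma$
exchanges the highest vectors and multiplies lengths in the
$\nu$-isotypic part by $q^{(c(\lambda+\mu)-c(\nu))/2}$.
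\smallskip

So $\hat\sigma$ lifts the crystal map
$B(\lambda)\otimes B(\mu)\to B(\mu)\otimes B(\lambda)$ which identifies
the Cartan components and kills the others. We call this map the
\emph{swap}. It is the Cartan braiding of Matassa and Yuncken \cite{MY};
see also \cite{KT}.

A highest element of weight zero has the form $x=u_\lambda\otimes y$,
where $y$ is the lowest element of a component isomorphic to
$B(\lambda^*)$. Its \emph{promotion} is $\pr x=y'\otimes\ell_\lambda$,
where $y'$ is the highest element of that component. The next two lemmas
are known from the study of cyclic sieving \cite{WeC,FK}.

\begin{lemma}\label{rot}
If $v$ is invariant and $v\equiv x$ then $\rot v\equiv\pm\pr x$. The sign
depends only on $\lambda$.
\end{lemma}
\begin{proof}
Let $g$ lift the embedding of $B(\lambda^*)$ with $y$ in its image, and
let $e\equiv u_\lambda\otimes\ell_{\lambda^*}$ be a unit cup. Then
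$v\equiv(1\otimes g)e$. Since $\rot$ is an isometry,
$\rot v\equiv(g\otimes1)\rot e$ and
$\rot e\equiv\pm u_{\lambda^*}\otimes\ell_\lambda$.
\end{proof}

\begin{lemma}\label{count}
For large $d$, the number of closed walks in $B_i^{\otimes d}$ fixed by
promotion is the number of elements of $B_i$ of weight zero.
\end{lemma}
\begin{proof}
The operator $\rot$ on $\Inv(V_i^{\otimes d})$ has finite order, so its
trace does not depend on $q$. At $q=0$ the trace is, up to sign, the
number of fixed walks. At $q=1$ it is the multiplicity of the trivial
character in $g\mapsto\chi(g^d)$, where $\chi$ is the character of $V_i$.
By Weyl's formula this is
\begin{equation}\label{trace}
\sum_{w}\det(w)\dim (V_i)_{(\rho-w\rho)/d}.
\end{equation}
For large $d$ only $w=1$ contributes.
\end{proof}

\begin{defn}
A closed walk $x$ of length $dm$ is $d$-symmetric if $\pr^m x=x$. Its
blocks are its $d$ consecutive subwords of length $m$.
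\end{defn}

\begin{lemma}\label{blocks}
The blocks of a $d$-symmetric walk $x$ have the same type and lie in the
same component. If $s$ is a crystal map from words of this type to words
of another type, then $s^{\otimes d}(x)$ is zero or $d$-symmetric.
\end{lemma}
\begin{proof}
Promotion rotates the type, so the blocks have the same type. Rotation
by one block intertwines $g_1\otimes g_2\otimes\dots\otimes g_d$ with
$g_2\otimes\dots\otimes g_d\otimes g_1$ for any module maps $g_k$ on the
blocks. By (a) and Lemma \ref{rot}, the same holds for promotion and
crystal maps. Apply this with one $g_k$ the projection on a component
and the others the identity, and then with all $g_k$ equal to $s$.
\end{proof}

A \emph{move} on a $d$-symmetric walk is either $\pr^{\pm1}$, or the
simultaneous swap of the letters in positions $k$ and $k+1$ of every
block, provided this is not zero. Moves are reversible and preserve
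$d$-symmetry.

\begin{prop}\label{shrink}
Let $x$ be a $d$-symmetric walk of length $n=dm$ with $m\ge2$. There is a
sequence of moves after which, for some $k<m$, the letters in positions
$k$ and $k+1$ of each block lie outside the Cartan component. It uses at
most $Ndn$ swaps, where $N$ depends only on $\g$.
\end{prop}
\begin{proof}
Let $X=V_{i_1}$ and $Y=V_{i_2}\otimes\dots\otimes V_{i_m}$, and consider
\[ \Theta=\rot^{-1}\circ\,(\sigma_{X,Y})^{\otimes d}
   \quad\text{on}\quad\Inv\bigl((X\otimes Y)^{\otimes d}\bigr). \]
Draw an invariant in a disc and $\Theta$ in an annulus around it. The
$Y$ strands are radial, and the $X$ strands pass over them and advance by
$1/d$ of a turn. So in $\Theta^d$ the $X$ strands make one full turn.
Let $\beta\colon(X\otimes Y)^{\otimes d}\to X^{\otimes d}\otimes
Y^{\otimes d}$ be the braid which carries the $X$ strands to the left over
the $Y$ strands. It has fewer than $d^2(m-1)$ crossings of fundamental
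strands. The $X$ strands and the $Y$ strands lie in two separate layers,
and an isotopy in each layer gives
\[ \beta\Theta^d\beta^{-1}
   =\rot^{-d}\circ\,\sigma_{X^{\otimes d},Y^{\otimes d}}
   =\vartheta_{X^{\otimes d}}^{-1}\otimes1 . \]
The second equality is the removal of a curl, and holds on invariants in
any ribbon category. The map $\vartheta^{-1}$ acts on $V(\nu)$ by
$q^{c(\nu)}$ with $c(\nu)\ge0$, so it preserves the lattice.

Define $\hat\Theta$ in the same way as $\Theta$, with $\hat\sigma$ at each
of the $d(m-1)$ crossings. Since $\g$ is simple,
$\delta=\min_{i,j}(\omega_i,\omega_j)$ is positive. Choose $\kappa\ge0$
so that $q^\kappa\sigma^{\pm1}$ preserves the lattices for all pairs of
fundamental modules, and choose an integer $N>2\kappa/\delta$. Then
\[ \hat\Theta^{Nd}=q^e\beta^{-1}(\vartheta^{-N}\otimes1)\beta,
   \qquad e\ge N\delta d^2(m-1)>2\kappa d^2(m-1), \]
and so $\hat\Theta^{Nd}\equiv0$. Up to sign, the reduction of
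$\hat\Theta^{Nd}$ is a composite of simultaneous swaps and inverse
promotions, with fewer than $Ndn$ swaps in all. Apply these to $x$ in
turn, and stop just before the first one which gives zero. By
Lemma \ref{blocks} the pair to be swapped then lies outside the Cartan
component in every block.
\end{proof}

\section{Diagrams}
\begin{defn}
A diagram is a graph embedded in a disc, with univalent vertices at $n$
numbered points of the boundary. The edges are oriented and labelled by
fundamental modules; reversing an edge dualises its label. Each interior
vertex has a marked corner and is labelled by an invariant in the tensor
product of the labels around it, read from that corner.
\end{defn}
Contracting along the edges gives an invariant tensor, and rotating the
diagram by one step applies $\rot$. The identifications of dual modules
affect this tensor only by a non-zero scalar. If the label of a vertex is
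fixed by $\rot$ up to sign, we call the vertex \emph{symmetric} and omit
its mark. A diagram \emph{represents} a closed walk $x$ if a scalar
multiple of its tensor is $\equiv x$. A diagram with $dm$ boundary points
is \emph{$d$-symmetric} if rotation by $m$ steps preserves it.

For each dominant weight $\nu$, fix a tensor product $A(\nu)$ of
fundamental modules with Cartan component $V(\nu)$. Let
$\iota\colon V(\nu)\to A(\nu)$ and $\pi\colon A(\nu)\to V(\nu)$ be the
maps matching the highest vectors. They preserve the lattices.

\begin{defn}\label{pieces}
The pieces are the following finitely many vertices.
\begin{enumerate}
\item For each pair $i,j$, the \emph{diamond}
$V_i\otimes V_j\to V(\omega_i+\omega_j)\to V_j\otimes V_i$ which lifts the
swap.
\item For each component $B(\nu)\subset B_i\otimes B_j$ other than the
Cartan component, a \emph{fork} $g\pi\colon A(\nu)\to V_i\otimes V_j$,
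where $g$ lifts the inclusion.
\item For each $b\in B_i$ of weight zero, with $\mu=\ve(b)=\vp(b)$, a
\emph{triangle} $(\iota\otimes1)T\pi\colon A(\mu)\to A(\mu)\otimes V_i$.
Here $T\colon V(\mu)\to V(\mu)\otimes V_i$ lifts the embedding with
$u_\mu\mapsto u_\mu\otimes b$.
\end{enumerate}
\end{defn}
The lifts may be chosen arbitrarily. The \emph{wheel} $w_d(b)$ is the
diagram made by joining $d$ copies of the triangle of $b$ in a ring, with
the edges $V_i$ running out to the boundary. It is $d$-symmetric.

\begin{example}
The crystal of the seven dimensional representation $V$ of $G_2$ has one
element of weight zero, and for this element $V(\mu)=V$. The triangle is
the trivalent vertex. The wheel is a face with $d$ sides and one boundary
edge at each corner.
\end{example}

Closing up a ring is not a crystal map, so the behaviour of a wheel at
$q=0$ needs a separate argument. We use a transfer operator, as in the
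theory of finitely correlated states \cite{FNW}.

\begin{prop}\label{wheel}
There is an integer $d_0$, depending only on $\g$, such that for
$d\ge d_0$ every closed walk of length $d$ fixed by promotion is
represented by a wheel.
\end{prop}
\begin{proof}
Fix $b\in B_i$ of weight zero and put $V=V_i$ and $E=V(\mu)$. Rescale $T$
by a scalar $\equiv1$ so that $T^\dagger T=1$. Let
$T_k\colon E\to E\otimes V^{\otimes k}$ be the $k$-th iterate of $T$, and
let $S_k\colon E^*\otimes E\to V^{\otimes k}$ be obtained by bending its
output $E$ round to the left. So $S_k$ is an arc of the wheel with $k$
spokes. We first show that a multiple of $S_k$ is an isometry at $q=0$
when $k$ is large.

Let $T'\colon E^*\to V\otimes E^*$ be the rotation of the vertex $T$.
Applying $1\otimes T$ and $T'\otimes1$ to a unit cup in $E^*\otimes E$
gives two invariants which are rotations of each other. By (b) and
Lemma \ref{rot}, $T'$ is an isometry and, up to sign, it lifts an embedding
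$t\colon B(\mu^*)\to B_i\otimes B(\mu^*)$. The diagram of
$S_k^\dagger S_k$ is a ladder with $k$ rungs. Turned through a right angle
it is $R^k$, where
\[ R=(1\otimes T'^\dagger)(T\otimes1)\in\End(E\otimes E^*). \]
On the trivial summand $R$ acts by the partial trace of $TT^\dagger$ over
$V$, which is $1$.

We claim that at $q=0$ the map $R$ is nilpotent on the other summands. Up
to sign it reduces to a crystal map, so it is enough to show that
$u_\mu\otimes\ell_{\mu^*}$ is the only highest element which can be
periodic. Now $u_\mu\otimes y$ is sent to $u_\mu\otimes y'$ if
$t(y')=b\otimes y$, and to zero if there is no such $y'$. Suppose that
$u_\mu\otimes y$ has period $p$, and let
$t_p\colon B(\mu^*)\to B_i^{\otimes p}\otimes B(\mu^*)$ be the $p$-th
iterate of $t$. Then $y$ belongs to
\[ F=\{z\in B(\mu^*): t_p(z)=b^{\otimes p}\otimes z\}. \]
Write $\mu=\sum\mu_j\omega_j$. For $z\in F$ and every $j$ we have
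\[ \ve_j(z)=\ve_j(b^{\otimes p}\otimes z)\ge\ve_j(b^{\otimes p})
   =\mu_j=\vp_j(b^{\otimes p}). \]
Hence $f_j$ acts on the last factor of $b^{\otimes p}\otimes z$, and
$f_jz$ is zero or in $F$. If $y\ne\ell_{\mu^*}$, it follows that $F$
contains $e_j\ell_{\mu^*}$ for some $j$. But
$\ve_j(e_j\ell_{\mu^*})=\mu_j-1$, contrary to the inequality. This proves
the claim.

Therefore $R^k$ converges $q$-adically to the projection on the trivial
summand. This projection is a cap followed by a cup, divided by
$\dim_qE$. Turning it back gives the identity of $E^*\otimes E$ divided
by $\dim_qE$. So for large $k$ the map $\hat S_k=(\dim_qE)^{1/2}S_k$
satisfies $\hat S_k^\dagger\hat S_k\equiv1$, and by (b) it preserves the
lattices.

Let $e\in(E^*\otimes E)^{\otimes2}$ consist of two nested unit cups. Put
$u=u_{\mu^*}\otimes u_\mu$ and $\ell=\ell_{\mu^*}\otimes\ell_\mu$, so that
$e\equiv\pm u\otimes\ell$. Straightening a zigzag shows that
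$(1\otimes\hat S_k)e$ is the image of a unit cup under $1\otimes T_k$. At
$q=0$ this says
\[ u\otimes\hat S_k(\ell)=\pm u_{\mu^*}\otimes T_k(\ell_\mu). \]
The right side is a single crystal element up to sign. So
$\hat S_k(\ell)=\pm z_k$ for a word $z_k$ with
$T_k(\ell_\mu)=u_\mu\otimes z_k$. Since $\hat S_k$ commutes with the
crystal operators, $z_k$ is the lowest element of a component isomorphic
to $B(\mu+\mu^*)$, and $\hat S_k(u)=\pm y_k$ where $y_k$ is the highest
element. This component contains $b^{\otimes k}$, because
$T_k(u_\mu)=u_\mu\otimes b^{\otimes k}$ is connected to $T_k(\ell_\mu)$.

The tensor of $w_{k+l}(b)$ is a multiple of
$(\hat S_k\otimes\hat S_l)e$. So for large $k$ and $l$ this wheel
represents the closed walk $y_k\otimes z_l$, which is fixed by promotion
by Lemma \ref{rot}. The number of raising operators which take
$b^{\otimes k}$ to $y_k$ is the height of $\mu+\mu^*$, and does not depend
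on $k$. Thus for large $k$ more than half of the letters of $y_k$ equal
$b$. Distinct elements $b$ therefore give distinct walks. By
Lemma \ref{count} they give all the fixed walks once $k+l$ is large.
\end{proof}

There are finitely many closed walks $x$ of length $d<d_0$ fixed by
promotion. For each of them choose an invariant $v\equiv x$. Then
$\rot v\equiv\eta v$ with $\eta=\pm1$ and $\eta^d=1$, so
$\frac1d\sum_{k=0}^{d-1}(\eta\rot)^kv$ labels a symmetric vertex which
represents $x$. We call these vertices \emph{hubs}. There is no hub with
$d=1$, and a hub with $d=2$ is simply an edge.

\section{Bases}
The first form of our result is the following.
\begin{theorem}\label{main}
Let $\g$ be a simple Lie algebra. One can assign a diagram $W(x)$ to each
closed walk $x$ so that:
\begin{enumerate}
\item $W(x)$ represents $x$, and the diagrams for the walks of type
$(i_1,\dots,i_n)$ give a basis of
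$\Inv(V_{i_1}\otimes\dots\otimes V_{i_n})$ over $\Q(q)$;
\item $W(\pr x)$ is $W(x)$ rotated by one step;
\item every interior vertex of $W(x)$ is a piece, except for at most one
hub, whose valence is the order of the stabiliser of $x$ in
$\mathbb Z/n$;
\item $W(x)$ has at most $Cn^2$ vertices, where $C$ depends only on $\g$.
\end{enumerate}
\end{theorem}
\begin{proof}
Fix $d\ge1$. We first show that every $d$-symmetric walk $x$ is
represented by a $d$-symmetric diagram made of pieces and at most one
hub, which is $d$-valent and lies at the centre. We use induction on
\[ |x|=\sum_k\langle\omega_{i_k},2\rho^\vee\rangle, \]
where $2\rho^\vee$ is the sum of the positive coroots. This is an integer
between the length of $x$ and a constant multiple of the length.

Let $x$ have length $dm$. If $m=0$ take the empty diagram. If $m=1$ take a
hub when $d<d_0$, and a wheel when $d\ge d_0$.

Suppose $m\ge2$, and apply the moves of Proposition \ref{shrink} to get a
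walk $x'$ with $|x'|=|x|$. By Lemma \ref{blocks}, the distinguished pairs
of letters in the $d$ blocks all lie in one component
$B(\nu)\subset B_i\otimes B_j$, and $\nu<\omega_i+\omega_j$. Replace each
pair by the corresponding word in the Cartan component of the crystal of
$A(\nu)$. By the same lemma the result $x''$ is a $d$-symmetric walk, and
$|x''|\le|x|-2d$.

Take the diagram for $x''$ given by induction, and surround it by an
annulus containing $d$ forks, one in each block. The new diagram is
$d$-symmetric. It represents $x'$, because the forks lift the crystal map
which undoes the replacement. Now undo the moves in reverse order. For a
simultaneous swap add an annulus containing $d$ diamonds, and for
$\pr^{\pm1}$ rotate the diagram and use Lemma \ref{rot}. This gives a
$d$-symmetric diagram which represents $x$.

There are at most $|x|/2d$ stages in this construction. Each adds $d$
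forks and at most $Nd|x|$ diamonds, and the initial diagram has at most
$d$ interior vertices. So the number of vertices is $O(|x|^2)$.

Now choose one walk $x$ in each orbit of promotion. Let the orbit have $m$
elements, put $d=n/m$, and let $W(x)$ be the diagram just constructed.
Define $W(\pr^kx)$ to be $W(x)$ rotated by $k$ steps. This is well defined
because $W(x)$ is $d$-symmetric. It gives (2), (3) and (4), and by
Lemma \ref{rot} every diagram represents its walk. Hence the suitably
scaled tensors of a given type are linearly independent at $q=0$, and so
over $\Q(q)$. Their number is the dimension of the space of invariants.
\end{proof}

\begin{example}
The swap on $B_i\otimes B_i$ fixes the Cartan component, so diamonds with
$i=j$ can be left out. For $\mathfrak{sl}_2$ the only fork is a cup, and
the construction then gives the non-crossing matchings.
\end{example}

\begin{example}\label{need}
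Let $V$ be the vector representation of $\mathfrak{sp}_{2r}$ and let
$d=2k$ with $2\le k\le r$. Here $\rho=(r,\dots,1)$. The only non-zero term
of \eqref{trace} comes from changing the sign of the coordinate equal to
$k$, so rotation on $\Inv(V^{\otimes d})$ has trace $-1$. Any basis of
diagrams preserved by rotation must therefore contain a $d$-symmetric
diagram. Its centre is not in a face, since a sector would then give a
non-zero map $X\to X\otimes V$ with $X$ a tensor product of fundamental
modules, and $V$ has non-trivial central character. Nor is it inside an
edge, since $d>2$. So there is a vertex of valence at least $d$ at the
centre.
\end{example}

\section{Trivalent diagrams}
Fix a basis of each space $\Inv(V_i\otimes V_j\otimes V_k)$ which
specialises to a basis at $q=1$. A diagram is \emph{trivalent} if all its
interior vertices are labelled by these tensors.

\begin{theorem}\label{triv}
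Let $\g$ be a simple Lie algebra and let $n\ge0$. One can assign a diagram
$W'(x)$ to each closed walk $x$ of length $n$ so that the diagrams of
each type give a basis of the invariants over $\Q(q)$, and $W'(\pr x)$ is
$W'(x)$ rotated by one step. Each $W'(x)$ is trivalent, except that if the
stabiliser of $x$ has order $d$ with $3\le d<d_0$ there may be one
symmetric $d$-valent vertex at the centre.
\end{theorem}

In rank one the non-crossing matchings suffice, so assume the rank is at
least two. For tensor products $X$ and $Y$ of fundamental modules, let
$Z(X,Y)\subset\Hom(X,Y)$ be the Zariski closure over $\Q(q)$ of the set of
scalar multiples of single trivalent diagrams. The family $Z$ is closed
under composition, tensor product, rotation and $q$-adic limits. We will
show that the pieces can be chosen in $Z$.

We count $B_2$ as $C_2$ and $D_3$ as $A_3$. Outside types $A$ and $C$ the
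adjoint module $V(\theta)$ is fundamental, and it occurs once in each
$V_i\otimes V_i^*$. In these types let
$\Omega_{ij}\in\End(V_i\otimes V_j)$ be the diagram in which the two
strands are joined by one edge labelled $V(\theta)$. We scale it so that
at $q=1$ it is $\sum x_a\otimes x^a$ for dual bases of $\g$. This acts on
$V(\nu)$ by $\frac12(c(\nu)-c(\omega_i)-c(\omega_j))$.

\begin{lemma}\label{span}
The trivalent diagrams span $\Hom(X,Y)$.
\end{lemma}
\begin{proof}
For types $A$ and $C$ see \cite{CKM} and \cite{BERT}. Types $B$ and $G$
are also known \cite{BER,Ku}, but the following argument covers all types
other than $A$ and $C$. It is enough to work at $q=1$.

Call the following modules \emph{generators}: the spin module in type $B$;
the vector module and one half-spin module in type $D$; and a module of
dimension $27$, $56$, $248$, $26$, $7$ in types $E_6$, $E_7$, $E_8$,
$F_4$, $G_2$ respectively. The standard decompositions show two things.
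First, every fundamental module is reached from the generators by
repeatedly taking a fundamental summand of the product of two modules
already reached. Second, the square of a generator is multiplicity free
and its highest weights are totally ordered.

By the second fact the eigenvalues of $\Omega_{ii}$ separate the summands
of the square of a generator, so the flip is a polynomial in
$\Omega_{ii}$. In type $D$ the Clifford relation writes the flip of the two
generators as a combination of two trivalent diagrams. By the first fact
and naturality, every flip is in the span of the trivalent diagrams. The
span also contains cups and caps, and is closed under composition, tensor
product and Hermitian adjoint. By Tannaka--Krein duality (see \cite{Sc})
it consists of all maps commuting with the group $\Gamma$ of those families
$(h_i)\in\prod U(V_i)$ which preserve every trivalent diagram.

The group $\Gamma$ contains the compact simply connected group $G$ of
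$\g$. An element of $\Gamma$ acts on $V(\theta)=\g$ by an automorphism. It
preserves the maps $\g\otimes V_i\to V_i$, so this automorphism fixes the
class of each $V_i$ and is inner. After multiplying by an element of $G$,
each $h_i$ is a scalar. These scalars are determined by their values on
the generators. The value $z$ satisfies $z^2=1$ in types $B$ and $E_7$,
$z^3=1$ in type $E_6$, and $z^2=z^3=1$ in types $E_8$, $F_4$, $G_2$. In
type $D_r$ the values satisfy $z_1^2=1$ and $z_r^2=z_1^{r-2}$. In each
case the centre of $G$ accounts for all solutions. Hence $\Gamma=G$.
\end{proof}

\begin{lemma}\label{proj}
The projection of any tensor product of fundamental modules on its Cartan
component lies in $Z$.
\end{lemma}
\begin{proof}
We begin with the projection $P_{ij}$ on $V_i\otimes V_j$.

In type $C_r$ let $H\in\End(V_1\otimes V_1)$ be the projection on $V_2$
turned through a right angle. At $q=1$ its eigenvalues on $V(2\omega_1)$,
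$V_2$ and $V(0)$ are proportional to $r-1$, $-(r+1)$ and $(r-1)(2r+1)$.
The numbers $(r+1)/(r-1)$ and $2r+1$ are multiplicatively independent,
since $r+1$ is prime to $2r+1$. The same then holds for the ratios of the
eigenvalues over $\Q(q)$. So the multiples of the powers of $H$ are dense
in $\End(V_1\otimes V_1)$.

In type $A_r$ the same construction gives an isomorphism
$H\colon V_1\otimes V_1^*\to V_1^*\otimes V_1$. At $q=1$ the two
eigenvalues of $H^\dagger H$ have ratio $r^2>1$. So the multiples of the
maps $H(H^\dagger H)^k$ are dense in their two dimensional space. After a
rotation, $Z$ again contains $\End(V_1\otimes V_1)$.

In both types $Z$ therefore contains $\hat\sigma$ on $V_1\otimes V_1$.
Each $V_i$ is a retract of a power of $V_1$ by trivalent diagrams, so by
naturality $Z$ contains $\hat\sigma$ on every $V_i\otimes V_j$. By (c),
$\hat\sigma^{2k}$ converges $q$-adically to $P_{ij}$.

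In the remaining types let $L_k\in\End(V_i\otimes V_j)$ be the following
trivalent diagram. Join the two strands by two edges labelled $V(\theta)$,
and join these edges to each other by $2k$ rungs, also labelled
$V(\theta)$. The module $V(\theta)^{\otimes2}$ is multiplicity free. If one
rung acts on its summand $V(\nu)$ by $r_\nu$, then
\[ L_k=\sum_\nu r_\nu^{2k}L^{(\nu)}, \]
where $L^{(\nu)}$ does not depend on $k$. The map $L^{(0)}$ is a multiple
of the identity and $L^{(\theta)}$ is a multiple of $\Omega_{ij}$. Both are
non-zero at $q=1$, where they are proportional to
$\sum x_ax^a\otimes x_bx^b$ and $\sum[x_a,x_b]\otimes[x^a,x^b]$. In these
types the other summands satisfy $\theta<\nu\le2\theta$, and
$c(2\theta)<3c(\theta)$ because the dual Coxeter number exceeds two. At
$q=1$ we have $r_\nu=\frac12c(\nu)-c(\theta)$, so there
\[ |r_0|>|r_\theta|>|r_\nu|\qquad(\nu\ne0,\theta). \]

Specialise $q$ to a transcendental real number near $1$. These
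inequalities persist, and the eigenvalue of $\Omega_{ij}$ on the Cartan
component still exceeds the real parts of its eigenvalues on the other
summands. After rescaling, $L_k=1+s_k\Omega_{ij}+o(s_k)$, where the $s_k$
are non-zero, have the same sign and tend to zero. Suitable powers of the
$L_k$ converge to $\exp(s\Omega_{ij})$ for any real $s$ of that sign.
A homogeneous polynomial over $\Q(q)$ which vanishes on all trivalent
diagrams thus vanishes at these exponentials, and by analyticity it does
so for all real $s$. Rescaling and letting $s\to+\infty$ shows that it
vanishes at $P_{ij}$. The specialisation is injective on $\Q(q)$, so
$P_{ij}\in Z$.

By Lemma \ref{span} some trivalent diagram $V_i\otimes V_j\to V_j\otimes
V_i$ is non-zero on the Cartan component. Composing it with $P_{ij}$ shows
that the diamonds lie in $Z$. Finally, on any tensor product of
fundamental modules take the full twist braid, and let $\Delta\in Z$ be
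obtained by putting a diamond at each crossing. Then $\Delta$ is the
identity on the Cartan component $V(\lambda)$. At $q=0$ it agrees with the
same braid made from $\hat\sigma$, which acts on $V(\nu)$ by
$q^{c(\lambda)-c(\nu)}$. Hence $\Delta^k$ converges $q$-adically to the
required projection.
\end{proof}

Extend $Z$ to tensor products of arbitrary simple modules by declaring
that $f\in Z$ if $\iota f\pi\in Z$, where $\iota$ and $\pi$ are applied to
each factor. The extended family is closed under composition and tensor
product. By Lemma \ref{proj} it contains $\pi w\iota$ for every trivalent
diagram $w$, and by Lemma \ref{span} these maps span. Thus \emph{$Z$
contains every one dimensional space $\Hom(X,Y)$}.

\begin{lemma}\label{lifts}
Every embedding $B(\nu)\to B(\lambda_1)\otimes\dots\otimes B(\lambda_k)$
has a lift in $Z$.
\end{lemma}
\begin{proof}
We follow the growth construction of \cite{We}. Call a simple module
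\emph{small} if it is minuscule or its highest weight is the dominant
short root. Let $M$ be small and let $b$ be in its crystal. The non-zero
weights of $M$ have multiplicity one, and the elements of weight zero have
distinct fundamental weights as their values of $\ve$. So $V(\vp(b))$
occurs exactly once in $V(\ve(b))\otimes M$. If $\lambda=\lambda'+\ve(b)$
with $\lambda'$ dominant, then the composite
\begin{multline*}
V(\lambda+\wt b)\to V(\lambda')\otimes V(\vp(b))\\
\to V(\lambda')\otimes V(\ve(b))\otimes M\to V(\lambda)\otimes M
\end{multline*}
lifts the embedding with highest element $u_\lambda\otimes b$. It is built
from maps in one dimensional spaces, so it lies in $Z$. Reversing the
arrows gives a lift in $Z$ of the projection on this component.

Composing these maps along a walk, we get lifts in $Z$ of the inclusion
of, and the projection on, any component of a product of crystals of small
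modules. The sum of the small modules is faithful and self-dual, so each
$B(\lambda_j)$ is such a component. Now include $B(\nu)$ in the product of
all the small crystals involved, and project each group of factors on the
corresponding $B(\lambda_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triv}]
The diamonds lie in $Z$, and by Lemma \ref{lifts} we can choose the forks
and triangles in $Z$. Construct the diagrams $W(x)$ of Theorem \ref{main}
with these pieces. Now regard the tensor of each piece as a variable in
its space of module maps, keeping the hubs fixed. For each type of length
$n$ take the determinant of the tensors of the $W(x)$ in a fixed basis of
the invariants, and multiply these determinants together.

The product is a polynomial which is homogeneous in each variable. By
Theorem \ref{main} it is non-zero at a point whose coordinates lie in $Z$.
A product of dense subsets is dense in the product. So the polynomial is
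non-zero at a point each of whose coordinates is the tensor of a single
trivalent diagram. Let $W'(x)$ be obtained from $W(x)$ by substituting
these diagrams for the pieces. The $W'(x)$ of each type give a basis.
Every occurrence of a piece receives the same diagram, so the substitution
commutes with rotation.
\end{proof}

\end{document}
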